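\documentclass[letterpaper]{amsart}
\usepackage[letterpaper]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\fH}{\mathfrak{H}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\sX}{\mathsf{X}}
\newcommand{\sd}{\mathsf{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\OP}{O_{\PP}(N^{1/3})}
\DeclareMathOperator{\inv}{inv}

\title[Shocks and Optimal Scales for the Stochastic Six-Vertex Model]{Local Statistics at Shocks and Optimal Scales for the Stochastic Six-Vertex Model}
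\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the stochastic six-vertex model on a cylinder of size $N$ with arbitrary boundary data. Aggarwal proved that it has a limit shape, and identified its local statistics at continuity points of the limiting density. We remove the continuity assumption. Around any point, including a shock, every local limit is a mixture of the translation-invariant Gibbs measures associated with the characteristics ending at that point; blocking measures appear in addition, but only at shocks between densities $0$ and $1$. We also show that the error in the limit shape is $O(N^{1/3}(\log N)^{2/3})$ and that, at regular points, the local statistics converge in total variation on boxes of size $o(N^{2/3})$. Both of these orders are optimal.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Preface}

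Two basic questions about a random surface on a large domain are whether it concentrates around a deterministic profile, and what it looks like near a given point. Aggarwal \cite{A20} addressed both for the stochastic six-vertex model of Gwa-Spohn \cite{GS} on a cylinder with arbitrary boundary data. He proved that the density of arrows converges to the entropy solution $G$ of a conservation law. Adapting work of Bahadoran-Mountford \cite{BM} on the asymmetric simple exclusion process (ASEP), he also proved that, on a box of fixed size around a continuity point of $G$, the model converges to a translation-invariant Gibbs measure $\mu(\rho)$.

These theorems leave two questions open. The first is what happens at the shocks, which $G$ develops even from smooth data. For the ASEP with piecewise constant product initial data, one sees a mixture of the product measures on the two sides of the shock \cite{FF,FFV}, because the randomness of the initial data spreads out the position of the shock. That mechanism is absent for deterministic data. Particular deterministic shocks have been analyzed using exact formulas, for instance in \cite{FN,Ne}, but we know of no description of the local statistics at shocks for the six-vertex model under general data.

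The second question concerns scales, since \cite{A20} gives no rate of convergence. Much is known about fluctuations for special data. Under step data they have order $N^{1/3}$ \cite{BCG}, and tail bounds were proved for stationary data by Landon-Sosoe \cite{LS} and for step data by Drillick and Haunschmid-Sibitz \cite{DH1}. Aggarwal-Corwin-Hegde \cite{ACH1,ACH2} proved convergence to the Kardar-Parisi-Zhang (KPZ) fixed point for data that converge under KPZ scaling; see \cite{ACS} for the periodic ASEP. These results do not give a uniform error bound for arbitrary data, or the law of the arrows on a growing box. For exponential last passage percolation, Bal\'azs-Busani-Sepp\"al\"ainen \cite{BBS} proved that the increments of the point-to-point passage time are close in total variation to stationary ones on boxes of size $o(N^{2/3})$. Their proof uses geodesics, which the six-vertex model does not have.

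In this paper we answer both questions. Theorem \ref{global} gives the exact order of the worst-case error in the limit shape. Theorem \ref{local} describes the local statistics at every point. Theorem \ref{meso} gives convergence in total variation on boxes of size $o(N^{2/3})$ around regular points.

Our starting point is a splitting lemma (Lemma \ref{split}). If the boundary data is cut at a site, then the height function equals the maximum of those generated by the two halves, up to an error with exponential tails; moreover, wherever one half dominates, it determines the arrows \emph{exactly}. The proof compares second and third class particles with a blocking measure. Related comparisons appear in \cite{Ne,DH1}, and a stochastic domination result of this type is proved in \cite{DH2}; we only need a simple bound on densities. Iterating the lemma gives a variational formula for the height function with polylogarithmic error. Such a formula is exact for the totally asymmetric exclusion process \cite{Se}. For the six-vertex model, a one-sided version of it, and its validity in the scaling limit, are in \cite{ACH2}.

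The splitting lemma substitutes for geodesics. It allows us to use the coupling approach to tail bounds from \cite{Ra,EJS,EGO,LS}, and the idea from \cite{BBS} of trapping the model between two jointly stationary ones. At shocks we must also show that two distant parts of the boundary are unlikely to nearly tie in the variational formula. We do this by a counting argument, based on the color-position symmetry of Borodin-Bufetov \cite{BB} and a one-sided form of the Hall-Littlewood Gibbs property of Corwin-Dimitrov \cite{CD}.

Throughout, $0<b_1<b_2<1$ and $\lambda>0$ are fixed. (The case $b_1>b_2$ follows by exchanging occupied and empty edges.) We set
\[
q=\frac{b_1}{b_2};\qquad \kappa=\frac{1-b_1}{1-b_2};\qquad \varphi(\rho)=\frac{\kappa\rho}{(\kappa-1)\rho+1}.
\]
Constants $c,C>0$ may change between lines. They may depend on $b_1,b_2,\lambda$ and on parameters declared to be fixed, but not on the boundary data. An event depending on a large parameter $t$ is \emph{overwhelmingly likely} if its probability is at least $1-Ce^{-c(\log t)^{3/2}}$. This property is preserved by intersecting polynomially many events.

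\subsection{The Model}

A six-vertex ensemble places at most one arrow on each edge, directed up or right, so that as many arrows leave each vertex as enter it. If $i_1,j_1$ count the vertical and horizontal arrows entering a vertex, and $i_2,j_2$ those leaving it, then its weight $w(i_1,j_1;i_2,j_2)$ is given by
\begin{gather*}
w(1,0;1,0)=b_1;\qquad w(1,0;0,1)=1-b_1;\qquad w(0,1;0,1)=b_2;\qquad w(0,1;1,0)=1-b_2;\\
w(0,0;0,0)=w(1,1;1,1)=1.
\end{gather*}
Let $L=\lfloor\lambda N\rfloor$ and $\mathfrak C=(\Z/N\Z)\times\{1,\dots,L\}$. Boundary data $\psi\in\{0,1\}^{\Z/N\Z}$ specifies the arrows entering $\mathfrak C$ from below, and the top boundary is free. The \emph{stochastic six-vertex model} on $\mathfrak C$ gives each ensemble $\mathcal E$ a probability proportional to the product $w(\mathcal E)$ of its vertex weights.

Let $\eta_t(x)$ indicate an arrow from $(x,t)$ to $(x,t+1)$, so $\eta_0=\psi$, and let $\chi_t(x)$ indicate one from $(x,t)$ to $(x+1,t)$. We extend both periodically to $x\in\Z$, and call $\eta_t$ the particle configuration on row $t$. The \emph{height function} is defined by
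\[
H(x,t)-H(x-1,t)=\eta_t(x);\qquad H(x,t-1)-H(x,t)=\chi_t(x),
\]
with $H(0,0)=0$ unless stated otherwise. We write $H_t$ for the linear interpolation of $H(\cdot,t)$.

\subsection{Infinite-Volume Gibbs Measures}
\label{Gibbs}

The model is also defined on the half-plane $\fH=\Z\times\Z_{\ge1}$, for any boundary data in $\{0,1\}^\Z$; see Section \ref{Basic}. Let $\Upsilon^{(\rho)}$ be the product Bernoulli measure of density $\rho\in[0,1]$. By \cite[Lemma A.2]{A18}, if $\eta_0$ has law $\Upsilon^{(\rho)}$, then so does each $\eta_t$, and for each $x$ the variables $(\chi_t(x))_{t\ge1}$ are independent Bernoulli with mean $\varphi(\rho)$. The stationary extension of this model to $\Z^2$ is the translation-invariant Gibbs measure $\mu(\rho)$.

For a finite or infinite word $\omega$ in the letters $0,1$, let $\inv(\omega)$ be the number of pairs $i<j$ with $\omega(i)=1$ and $\omega(j)=0$. For $j\in\Z$, let $\Omega_j$ be the set of configurations obtained from $\mathbf 1_{x>j}$ by finitely many transpositions, and let $\nu_j$ be the probability measure on $\Omega_j$ proportional to $q^{\inv}$. One row of the model maps $\nu_j$ to $\nu_{j+1}$ \cite[Proposition 6.4]{Lin}. We may therefore define the \emph{blocking measure} $\mu_j^{\mathrm{bl}}$ as the model on $\Z^2$ whose row $t$ has law $\nu_{j+t}$ for all $t\in\Z$. It tends to $\mu(0)$ as $j\to\infty$ and to $\mu(1)$ as $j\to-\infty$.

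\subsection{Results}

For $x\in\R$ and $t\ge0$, set
\[
\ell_\rho(x,t)=\rho x-\varphi(\rho)t;\qquad g(x,t)=\min_{\rho\in[0,1]}\ell_\rho(x,t).
\]
The function $g$ is concave and homogeneous, hence superadditive. For $t>0$ the minimizer is $\varrho(x/t)=\partial_xg(x,t)$, where $\varrho$ is the inverse of $\varphi'$ on $[\kappa^{-1},\kappa]$, equals $1$ to the left of this interval, and equals $0$ to its right. Since $\varphi''<0$ on $[0,1]$, the function $\varrho$ is non-increasing and Lipschitz, and
\begin{equation}\label{curv}
ct\big(\rho-\varrho(x/t)\big)^2\le \ell_\rho(x,t)-g(x,t)\le Ct\big(\rho-\varrho(x/t)\big)^2,
\end{equation}
where the upper bound requires $x/t\in[\kappa^{-1},\kappa]$. For $f:\R\to\R$ with slopes in $[0,1]$, define
\begin{equation}\label{HL}
\fP_tf(x)=\sup_{z\in\R}\big(f(z)+g(x-z,t)\big).
\end{equation}
These Hopf-Lax operators form a semigroup of contractions in the uniform norm. The function being maximized is non-decreasing for $z\le x-\kappa t$ and non-increasing for $z\ge x-t/\kappa$, so the supremum is attained between these points. For $K\ge0$, let
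\[
\cR_K(f;x,t)=\big\{\rho\in[0,1]: f\big(x-\varphi'(\rho)t\big)+g\big(\varphi'(\rho)t,t\big)\ge\fP_tf(x)-K\big\}.
\]
Equivalently, this is the set of values $\varrho((x-z)/t)$ over all $z$ that are \emph{$K$-optimal}, meaning that they attain the supremum in \eqref{HL} up to an error of at most $K$.

\begin{thm}\label{global}
Let $\Delta_N=\max_{x\in\Z}\max_{0\le t\le L}|H(x,t)-\fP_tH_0(x)|$. For any fixed $p>0$ there is a constant $C$ such that, for all $N\ge2$ and all boundary data,
\[
\PP\big[\Delta_N>CN^{1/3}(\log N)^{2/3}\big]\le CN^{-p}.
\]
Conversely, there is a constant $c>0$ such that, if $\psi$ is the indicator of an arc of $\lfloor N/2\rfloor$ sites, then $\Delta_N\ge cN^{1/3}(\log N)^{2/3}$ with probability tending to $1$.
\end{thm}

Now fix a measurable, $1$-periodic function $\Psi:\R\to[0,1]$ and set $h_0(u)=\int_0^u\Psi$. As in \cite{A20}, we consider boundary data $\psi=\psi^{(N)}$ satisfying
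\begin{equation}\label{data}
\lim_{N\to\infty}e_N=0,\qquad\text{where}\qquad e_N=\sup_{0\le u\le1}\big|N^{-1}H_0(Nu)-h_0(u)\big|.
\end{equation}
Set $h(u,v)=\fP_vh_0(u)$. Then $G=\partial_uh$ is the entropy solution of $\partial_vG+\partial_u\varphi(G)=0$ with initial data $\Psi$ \cite{Lax}, so Theorem \ref{global} implies \cite[Theorem 1.1]{A20}.

Let $\cR(u,v)=\cR_0(h_0;u,v)$ be the compact set of densities carried by the characteristics ending at $(u,v)$. By \eqref{HL}, $h(\cdot,v)$ is semiconvex for $v>0$. So $G(\cdot,v)$ has locally bounded variation, and its left and right limits at $u$ are the smallest and largest elements of $\cR(u,v)$. In particular, $\cR(u,v)=\{G(u,v)\}$ at a continuity point, and the next theorem contains \cite[Theorem 1.2]{A20}.

Given integers $U_N,V_N$, let $\mathcal P_N$ be the law of the ensemble translated so that $(U_N,V_N)$ is at the origin. Let $d_k$ denote the total variation distance between the restrictions of two laws to $[-k,k]^2$.

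\begin{thm}\label{local}
Assume \eqref{data}. Fix any $(u,v)\in\R\times(0,\lambda)$, abbreviate $\cR=\cR(u,v)$, and suppose that $N^{-1}(U_N,V_N)\to(u,v)$.
\begin{enumerate}
\item If $\{0,1\}\not\subseteq\cR$, then every weak limit point of $\mathcal P_N$ is a mixture of the measures $\mu(\rho)$ with $\rho\in\cR$. If $\{0,1\}\subseteq\cR$, then it is a mixture of these and of the blocking measures $\mu_j^{\mathrm{bl}}$.
\item If $\cR\subset(0,1)$, then there are probability measures $\pi_N$ on $[0,1]$, all of whose limit points are supported on $\cR$, such that
\[
\lim_{N\to\infty}d_{k_N}\Big(\mathcal P_N,\int\mu(\rho)\,\pi_N(d\rho)\Big)=0,\qquad\text{where}\qquad k_N=\big\lfloor N^{1/3}(\log N)^{-5}\big\rfloor.
\]
\end{enumerate}
\end{thm}

We call $(u,v)$ \emph{regular}, with density $\rho\in(0,1)$, if there is a constant $A$ such that $|G(u',v)-\rho|\le A|u'-u|$ for almost all $u'$. Functions of bounded variation are differentiable almost everywhere. So, for any $\Psi$ and $v>0$, the point $(u,v)$ is regular for almost every $u$ with $0<G(u,v)<1$.

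\begin{thm}\label{meso}
Assume that $e_N=O(N^{-2/3})$. Fix a regular point $(u,v)\in\R\times(0,\lambda)$ with density $\rho$, and set $(U_N,V_N)=(\lfloor uN\rfloor,\lfloor vN\rfloor)$. If $k_N=o(N^{2/3})$, then $\lim_{N\to\infty}d_{k_N}(\mathcal P_N,\mu(\rho))=0$.
\end{thm}

\begin{rem}
Mixtures cannot be avoided in Theorem \ref{local}. Suppose that $\cR=\{\rho_-,\rho_+\}\ne\{0,1\}$, and set $m_N(U)=\EE[\eta_{V_N}(U)]$. The limit points are translation-invariant, so $m_N(U_N+1)-m_N(U_N)\to0$ whenever $U_N/N\to u$. Applying the theorem on either side of $u$ gives sequences with $U_N^\pm/N\to u$ and $m_N(U_N^\pm)\to\rho_\pm$. Hence every mixture of $\mu(\rho_-)$ and $\mu(\rho_+)$ arises for some choice of $U_N$. Blocking measures arise at the shock emitted from the left end of a fully occupied arc, by Lemma \ref{blocking}.
\end{rem}

\begin{rem}
The exponents $\frac23$ and $\frac13$ in the box sizes are optimal. Under any mixture of the $\mu(\rho)$, the second difference $H(U+k,V)-2H(U,V)+H(U-k,V)$ has mean zero and variance at most $k$. Inside the rarefaction fan emitted by an occupied arc, Proposition \ref{tails} shows that it is at most $-ck^2/N$ with high probability, if $N^{2/3}\ll k\ll N$. So $d_k$ then tends to $1$. Similarly, on a straight shock of a piecewise constant profile with $e_N=O(N^{-1})$, Theorem \ref{global} shows that the second difference is at least $ck$ with high probability, if $N^{1/3}(\log N)^{2/3}\ll k\ll N$. We do not determine the optimal power of $\log N$ in Theorem \ref{local}.
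\end{rem}

In Section \ref{Couplings} we prove the splitting lemma and the variational formula. Section \ref{YB} derives two estimates from the Yang-Baxter equation, and Section \ref{Estimates} contains tail bounds. We prove Theorem \ref{global} in Section \ref{ProofGlobal}. We prove Theorem \ref{local} in Section \ref{ProofLocal}, assuming a proposition that is established in Section \ref{ProofNoShock}. Theorem \ref{meso} is proved in Section \ref{ProofMeso}.

\section{Couplings and a Variational Formula}
\label{Couplings}

In this section we couple the models with all boundary data, and use this coupling to express a general height function through those with step boundary data.

\subsection{The Basic Coupling}
\label{Basic}

We use the coupling described in \cite[Section 2.2]{ACH2}. Attach to each vertex of $\fH$ two Bernoulli variables $X,Y$ with means $b_1,b_2$, all independent; we call them the \emph{noise}. If exactly one arrow enters a vertex, then it goes straight if it is vertical and $X=1$, or if it is horizontal and $Y=1$. Otherwise it turns.

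Call a vertex \emph{reflecting} if $X=Y=0$. At such a vertex $j_2=i_1$, regardless of $j_1$. Each row contains reflecting vertices arbitrarily far to the left, so the noise determines an ensemble from any boundary data. All models on $\fH$ below are driven by the same noise, and random boundary data is independent of it.

\begin{lem}\label{speed}
There is an integer constant $C_0\ge\kappa$ such that, for any integers $a$ and $m\ge t\ge1$, the following holds with probability at least $1-e^{-cm}$. For every $b$, any two ensembles that have the same boundary data on $(a,b]$ and obey the noise on $(a,b]\times[1,t]$ coincide on $[a+C_0m,b]\times[1,t]$.
\end{lem}

\begin{proof}
Set $r_0=a$, and let $r_y$ be the first column to the right of $r_{y-1}$ with a reflecting vertex in row $y$. By induction on $y$, the ensembles coincide on $(r_y,b]\times\{y\}$. It remains to note that $r_t-a$ is a sum of $t$ independent geometric variables.
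\end{proof}

In particular, the model on $\fH$ is the almost sure local limit, as $M\to\infty$, of the models on $(-M,M]\times[1,t]$ with any data on the left side.

\begin{lem}\label{cylinder}
The rows of the model on $\mathfrak C$ form a Markov chain. There is a constant $c_0>0$ such that the following holds for $x\in\Z$ and $t\le\min\{c_0N,L-s\}$. Given row $s$, the model can be coupled with the half-plane model started at that row from $\eta_s$, so that they coincide on $[x-N/4,x+N/4]\times(s,s+t]$ with probability at least $1-Ce^{-cN}$.
\end{lem}

\begin{proof}
The total weight of a row with $n$ prescribed incoming arrows is the trace of a product of $2\times2$ stochastic matrices, $n$ of determinant $b_1$ and $N-n$ of determinant $b_2$. It thus equals $1+b_1^nb_2^{N-n}$. Since $n$ is conserved, the rows form a Markov chain whose transition probabilities are the weights divided by this number.

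Now place independent noise on $t$ rows of $\mathfrak C$. An ensemble $\mathcal E$ on these rows obeys the noise with probability $w(\mathcal E)$, and exactly one ensemble does so if every row has a reflecting vertex. This samples the model up to an error $Ce^{-cN}$ in total variation. Use the same noise on $N$ consecutive columns of $\fH$ centered at $x$, and apply Lemma \ref{speed}.
\end{proof}

\begin{rem}\label{rowbox}
Suppose that $1\ll k\ll N$. By these two lemmas, to show $d_k(\mathcal P_N,\int\mu(\rho)\pi_N(d\rho))\to0$, it suffices to show that the total variation distance between $\eta_{V_N-k-1}$ and $\int\Upsilon^{(\rho)}\pi_N(d\rho)$ on $[U_N-4C_0k,U_N+k]$ tends to $0$.
\end{rem}

We will often describe the model on a rectangle of width $m$ and height $t$ as follows. Take a down-right dual path from its top left to its bottom right corner. Reading the edges that it crosses gives a word of length $m+t$. Initially the path follows the left and bottom sides. We move it across one vertex at a time, until it follows the top and right sides. Each move replaces two adjacent letters $j_1i_1$ by $i_2j_2$. It changes $10$ to $01$ with probability $b_2$, and $01$ to $10$ with probability $b_1$. We call this operation a \emph{gate}. The measure $q^{\inv}$ on words is reversible for every gate.

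The noise preserves the pointwise order of words. So, if $\psi\le\psi'$, then every edge occupied in the first model is occupied in the second. In a rectangle with common left data, $H'-H$ is then non-decreasing along each of the above paths, whose endpoints do not move. Letting $M\to\infty$, we deduce that
\begin{equation}\label{mono}
\inf_x(H_0'-H_0)(x)\le H'-H\le\sup_x(H_0'-H_0)(x),\qquad\text{if $\psi\le\psi'$.}
\end{equation}

\subsection{Splitting the Boundary Data}

For $z\in\Z$, let $\zeta^z$ be the model with \emph{step} boundary data $\mathbf 1_{x\le z}$, and let $S_z$ be its height function, with $S_z(z,0)=0$. Abbreviate $\zeta=\zeta^0$ and $S=S_0$. All edges of $\zeta$ in the columns $x\le0$ are occupied, so $S(x,t)=x-t$ there, and $\zeta_t$ has exactly $t$ particles on the positive sites.

Given a model $\eta$ on $\fH$ with boundary data $\psi$, let $\eta^{\le z}$ and $\eta^{\ge z}$ be the models with boundary data
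\[
\psi^{\le z}=\psi\mathbf 1_{x\le z};\qquad \psi^{\ge z}=\mathbf 1_{x\le z}+\psi\mathbf 1_{x>z}.
\]
We normalize their height functions $H^{\le z}$ and $H^{\ge z}$ to equal $H$ at $(z,0)$. Both $\eta$ and $\zeta^z$ lie between $\eta^{\le z}$ and $\eta^{\ge z}$, so \eqref{mono} gives
\begin{equation}\label{lower}
H\ge H^{\le z}\ge H_0(z)+S_z;\qquad H\ge H^{\ge z}\ge H_0(z)+S_z.
\end{equation}
A \emph{discrepancy} is an edge occupied in $\eta^{\ge z}$ and empty in $\eta^{\le z}$.

\begin{lem}\label{split}
There are constants $c_1,C_1>0$ with the following property. For any $\psi$, $z$, and $t$, there is a random integer $\sd\ge0$, with $\PP[\sd\ge j]\le C_1e^{-c_1j}$ for all $j$, such that the following statements hold for all $x\in\Z$. Here $D(x)=H^{\ge z}(x,t)-H^{\le z}(x,t)$.
\begin{enumerate}
\item We have $H(x,t)\le\max\{H^{\le z}(x,t),H^{\ge z}(x,t)\}+\sd$.
\item If $D(x)\le-\sd$, then $\eta_t=\eta_t^{\le z}\le\zeta_t^z$ on $(-\infty,x]$. If $D(x)\ge\sd$, then $\eta_t=\eta_t^{\ge z}\ge\zeta_t^z$ on $(x,\infty)$.
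\item The restriction of $\eta_t$ to the discrepancies has at most $\sd$ inversions.
\end{enumerate}
\end{lem}

\begin{proof}
First work on $(-M,M]\times[1,t]$, with no arrows entering from the left. Along a down-right path, $H^{\ge z}-H^{\le z}$ increases by one at each discrepancy and is otherwise constant. Label each discrepancy by the value just after it, and let $\omega(i)$ be the occupation in $\eta$ of the discrepancy with label $i$. Initially $\omega(i)=\mathbf 1_{i>0}$.

By arrow conservation, $\omega$ can only change at a vertex entered by two discrepancies, where a gate is applied to two consecutive letters of $\omega$. The models $\eta^{\le z}$ and $\eta^{\ge z}$ do not use the noise at such vertices. So, conditional on these two models, $\omega$ evolves by a deterministic sequence of independent gates. Its initial law is bounded above by the invariant measure $q^{\inv}$, and hence so is its final law. Let $\sd$ be the final value of $\inv(\omega)$. The number of rearrangements of $\omega$ with $j$ inversions is at most the number of partitions of $j$, which is $e^{O(\sqrt j)}$. This gives the tail bound.

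Now observe that
\[
(H-H^{\le z})(x,t)=\#\{i\le D(x):\omega(i)=1\};\qquad (H-H^{\ge z})(x,t)=\#\{i>D(x):\omega(i)=0\}.
\]
The product of these two integers is at most $\sd$, which gives the first statement. Since $\omega$ is obtained from $\mathbf 1_{i>0}$ by $\sd$ adjacent transpositions, we have $\omega(i)=0$ for $i\le-\sd$ and $\omega(i)=1$ for $i>\sd$. This gives the second statement, and the third is immediate. To pass to $\fH$, take the limit inferior of $\sd$ as $M\to\infty$ and apply Fatou's lemma.
\end{proof}

\begin{prop}\label{var}
For any $\psi$, $x\in\Z$, and $t\ge2$, it is overwhelmingly likely that
\[
0\le H(x,t)-\max_{x-C_0t\le z\le x}\big(H_0(z)+S_z(x,t)\big)\le(\log t)^3.
\]
For any integer $z_0\in[x-C_0t,x]$, the same holds for $H^{\le z_0}$ and $H^{\ge z_0}$, with the maximum restricted to $z\le z_0$ and to $z\ge z_0$, respectively.
\end{prop}

\begin{proof}
The lower bounds follow from \eqref{lower}. For $a\le b$, let $H^{[a,b]}=(H^{\ge a})^{\le b}$. By Lemma \ref{speed}, it is overwhelmingly likely that $H(x,t)=H^{[x-C_0t,x]}(x,t)$. Splitting $H^{[a,b]}$ at $z\in[a,b]$ produces $H^{[a,z]}$ and $H^{[z,b]}$. We bisect $[x-C_0t,x]$ repeatedly, down to intervals of length one. This requires $O(t)$ applications of Lemma \ref{split}, arranged in $O(\log t)$ generations, and it is overwhelmingly likely that each has $\sd\le c(\log t)^2$. Finally, $H^{[z,z+1]}$ equals $H_0(z)+S_z$ if $\psi(z+1)=0$, and $H_0(z+1)+S_{z+1}$ otherwise. This proves the upper bound for $H$. For the last statement, start from $[x-C_0t,z_0]$ or $[z_0,x]$.
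\end{proof}

The dependence of $S_z(x,t)$ on $z$ is described by the following consequence of \cite{BB}.

\begin{lem}\label{reverse}
For any $(x,t)\in\fH$, the processes $(S_z(x,t))_{z\le x}$ and $(S(x-z,t))_{z\le x}$ have the same law.
\end{lem}

\begin{proof}
Consider the rectangle $(x-m,x]\times[1,t]$, and set $n=m+t$. Start from the word $12\cdots n$, and let each gate exchange an increasing pair of letters if $Y=1$ and a decreasing pair if $X=1$. Let $\sigma(i)$ be the final position of the letter $i$. For $0\le j\le m$, the letters $i\le n-j$ trace the arrows of $\zeta^{x-j}$. Counting the arrows that leave the rectangle gives
\[
S_{x-j}(x,t)=-\#\{i\le n-j:\sigma(i)>m\};\qquad S_{x-m}(x-m+j,t)=-\#\{i\le t:\sigma(i)>j\}.
\]
By \cite[Theorem 2.2]{BB}, for any sequence of such gates, $\sigma^{-1}$ has the law of the permutation produced by the same gates in the opposite order. Rotating the rectangle by $180$ degrees reverses the order of its gates and reflects their positions. Hence $\sigma$ has the same law as $\iota\sigma^{-1}\iota$, where $\iota(i)=n+1-i$. This substitution turns the first count above into the second, simultaneously for all $j$. Since $m$ is arbitrary, the lemma follows from translation invariance.
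\end{proof}

\section{Consequences of the Yang-Baxter Equation}
\label{YB}

In this section we prove one estimate for stationary data and one for step data. Both use the matrices $\sA,\sB,\sK$, indexed by $Q\in\Z_{\ge0}$, whose nonzero entries are
\[
\sA(Q,Q+1)=1;\qquad \sB(Q,Q-1)=1-q^Q;\qquad \sK(Q,Q)=q^Q.
\]
They satisfy
\begin{equation}\label{boson}
b_2\sA\sB-b_1\sB\sA=b_2-b_1;\qquad b_2\sA\sK=b_1\sK\sA;\qquad b_2\sK\sB=b_1\sB\sK.
\end{equation}
We write $c_q=\prod_{j\ge1}(1-q^j)>0$.

\subsection{Jointly Stationary Models}

The coupling in the next proposition is the two-class stationary measure, in the queueing form of \cite{Ma,ANP}. We include its verification for completeness.

\begin{prop}\label{queue}
Fix $\eps>0$, and let $\eps\le\rho<\rho'\le1-\eps$. There is a coupling $\xi_0\le\xi_0'$ of $\Upsilon^{(\rho)}$ and $\Upsilon^{(\rho')}$ such that the law of $(\xi_t,\xi_t')$ does not depend on $t$, and such that $\xi_0$ and $\xi_0'$ coincide on any given interval of $n$ sites with probability at least $1-C(\rho'-\rho)n^{1/2}$.
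\end{prop}

\begin{proof}
Give an edge class $1$ if it is occupied in both models, class $2$ if it is occupied only in $\xi'$, and class $3$ if it is empty. For $i<j$, a gate changes $ij$ to $ji$ with probability $b_2$, and $ji$ to $ij$ with probability $b_1$. Set $a=\rho/(1-\rho)$ and $a'=\rho'/(1-\rho')$, and define
\[
\sX_1(y)=a'y(\sB+ay);\qquad \sX_2(y)=a'y\sK;\qquad \sX_3(y)=1+ay\sA.
\]
After division by $(1+ay)(1+a'y)$, these matrices describe one step of a queue of length $Q$, which outputs a class. An arrival and a service occur independently, with odds $ay$ and $a'y$. If there is no service, then the output is $3$ and any arrival joins the queue. If both occur, then the output is $1$. If there is only a service, then with probability $q^Q$ the output is $2$; otherwise the output is $1$ and $Q$ decreases by one.

Let $\varpi$ be the probability vector with $\varpi(Q)$ proportional to $(a/a')^Q\prod_{j=1}^Q(1-q^j)^{-1}$. Then $a'\varpi\sB=a\varpi$ and $a\varpi\sA=a'\varpi(1-\sK)$, so
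\[
\varpi\sX_1(y)=ay(1+a'y)\varpi;\qquad \varpi\big(\sX_2(y)+\sX_3(y)\big)=(1+a'y)\varpi.
\]
Thus $\varpi$ is stationary for every $y$, and under it the outputs of class $1$ occur independently with odds $ay$. The outputs of class $1$ or $2$ are the services. So, running the stationary queue along $\Z$ from right to left with $y=1$ defines a coupling $\xi_0\le\xi_0'$ with the required marginals.

To prove stationarity, run the queue backwards along a down-right path in a rectangle, with $y=1$ on vertical edges and $y=\kappa$ on horizontal ones. A word $i_1\cdots i_m$ then has probability proportional to $\varpi\sX_{i_m}(y_m)\cdots\sX_{i_1}(y_1)\mathbf 1$. A gate maps this measure to the one for the next path, because $\sX_i(1)$ commutes with $\sX_i(\kappa)$ and, for $i<j$,
\begin{align*}
\sX_j(\kappa)\sX_i(1)&=(1-b_2)\sX_j(1)\sX_i(\kappa)+b_1\sX_i(1)\sX_j(\kappa);\\
\sX_i(\kappa)\sX_j(1)&=b_2\sX_j(1)\sX_i(\kappa)+(1-b_1)\sX_i(1)\sX_j(\kappa).
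\end{align*}
Indeed, using $\kappa(1-b_2)=1-b_1$, the two sides of either identity differ for $(i,j)=(1,2),(2,3),(1,3)$ by
\[
\pm(a')^2\kappa(b_2\sK\sB-b_1\sB\sK);\quad \pm aa'\kappa(b_2\sA\sK-b_1\sK\sA);\quad \pm aa'\kappa(b_2\sA\sB-b_1\sB\sA-b_2+b_1),
\]
respectively. These vanish by \eqref{boson}. So the top and bottom sides of the rectangle have the same law, and stationarity follows by letting its width tend to infinity.

Finally, set $\delta=\rho'-\rho$; we may assume that $\delta n^{1/2}\le1$. We have $\varpi(Q)\le c_q^{-1}(1-a/a')\le C\delta$ for all $Q$. Let $Q_0$ be the length of the queue as it enters the interval. Let $Z\ge0$ be the largest excess of services over arrivals during the first $j$ steps, over $0\le j\le n$. Then $Z$ is independent of $Q_0$, and $\EE[Z]\le\delta n+Cn^{1/2}\le Cn^{1/2}$ by Doob's inequality. The queue has length at least $Q_0-Z$ throughout the interval. So an output of class $2$ occurs with probability at most
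\[
\EE\big[\min\{1,nq^{Q_0-Z}\}\big]\le C\delta\big(\EE[Z]+\log n+1\big)\le C\delta n^{1/2}.\qedhere
\]
\end{proof}

\subsection{Raising the Step Height Function}

The next proposition is a one-sided form of the Gibbs property in \cite{CD}, which rests on the relation to Hall-Littlewood processes found in \cite{BBW}. We give a direct proof. Recall that $\zeta_t$ takes only countably many values.

\begin{prop}\label{raise}
Suppose that $\omega''$ is obtained from $\omega'\in\{0,1\}^\Z$ by filling $k$ empty positive sites and emptying $k$ occupied sites that lie to the right of all of them. Then $\PP[\zeta_t=\omega'']\ge c_q\PP[\zeta_t=\omega']$.
\end{prop}

\begin{proof}
Work on $[1,m]\times[1,t]$ with $m$ large, and set $n=m+t$. Let $\mathsf L(0,0)=\mathsf L(1,1)=1$, $\mathsf L(1,0)=\sA$, and $\mathsf L(0,1)=\sB$. For words $\omega,\omega'$ of length $n$, let $W(\omega,\omega')$ be the $(0,0)$ entry of $\mathsf L(\omega_n,\omega_n')\cdots\mathsf L(\omega_1,\omega_1')$. In terms of $Q_i=\sum_{j\le i}(\omega_j'-\omega_j)$, it vanishes unless $Q_n=0$ and all $Q_i\ge0$, in which case
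\begin{equation}\label{W}
W(\omega,\omega')=\prod_{i:\,Q_i>Q_{i-1}}(1-q^{Q_i}).
\end{equation}
For a down-right path $\Gamma$, let $W_\Gamma(\omega,\omega')=\kappa^jW(\omega,\omega')$, where $j$ counts the horizontal edges of $\Gamma$ occupied in $\omega'$. If a gate with transition matrix $\mathsf G$ moves $\Gamma$ to $\Gamma'$, then $W_\Gamma\mathsf G=\mathsf GW_{\Gamma'}$. Indeed, only two letters are involved, and in the basis $00,10,01,11$ the claim reduces to
\[
\mathsf M\operatorname{diag}(1,\kappa,1,\kappa)\,\mathsf G=\mathsf G\,\mathsf M\operatorname{diag}(1,1,\kappa,\kappa),
\]
where
\[
\mathsf M=\begin{pmatrix}1&\sB&\sB&\sB^2\\ \sA&1&\sB\sA&\sB\\ \sA&\sA\sB&1&\sB\\ \sA^2&\sA&\sA&1\end{pmatrix};\qquad
\mathsf G=\begin{pmatrix}1&0&0&0\\0&1-b_2&b_2&0\\0&b_1&1-b_1&0\\0&0&0&1\end{pmatrix}.
\]
Each entry of this identity follows from $\kappa(1-b_2)=1-b_1$, together with the first relation in \eqref{boson} for the two central diagonal entries.

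Let $p_\Gamma$ be the law of the word of $\zeta$ along $\Gamma$. On the initial path this word is $1^t0^m$, and $W(1^t0^m,\omega')=0$ unless $\omega'=1^t0^m$. So $p_\Gamma W_\Gamma=\kappa^tp_\Gamma$ on the initial path, and therefore on every path. On the final path, for any word $\omega'$ with no arrow on the right side, this reads
\[
p_\Gamma(\omega')=\kappa^{-t}\sum_\omega p_\Gamma(\omega)W(\omega,\omega').
\]
It thus suffices to show that $W(\omega,\omega'')\ge c_qW(\omega,\omega')$, assuming the right side is nonzero. Replacing $\omega'$ by $\omega''$ does not decrease any $Q_i$, so each factor in \eqref{W} weakly increases or disappears. New factors can only appear at the filled sites. At the $j$-th of these from the left, the new value of $Q_i$ is at least $j$. So the new factors have product at least $c_q$.
\end{proof}

Given integers $m,i,k\ge1$, an \emph{$(i,k)$-lift} of a configuration is obtained by filling $k$ empty sites of $I^-=((i-1)m,im]$ and emptying $k$ occupied sites of $I^+=((i+1)m,(i+2)m]$. A lift raises $S(\cdot,t)$ by exactly $k$ on $[im,(i+1)m]$, by between $0$ and $k$ on $((i-1)m,(i+2)m)$, and leaves it unchanged elsewhere. Let $\cA^{i,k}$ be the set of all $(i,k)$-lifts of elements of a set $\cA$.

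\begin{cor}\label{lift}
Fix $\eps>0$, and let $E\ge0$ satisfy $E+k\le\eps m/2$. Suppose that, for each element of $\cA$, there is some $\rho\in[\eps,1-\eps]$ such that its numbers of particles in $I^-$ and in $I^+$ are both within $E$ of $\rho m$. Then
\[
\PP[\zeta_t\in\cA^{i,k}]\ge c_q\,e^{-Ck(E+k)/m}\,\PP[\zeta_t\in\cA].
\]
\end{cor}

\begin{proof}
Configurations with different particle numbers $(n_-,n_+)$ in $(I^-,I^+)$ have different lifts, so we may assume that these numbers are constant on $\cA$. Each element of $\cA$ has $\binom{m-n_-}{k}\binom{n_+}{k}$ lifts, and each lift comes from at most $\binom{n_-+k}{k}\binom{m-n_++k}{k}$ elements. The ratio of these counts is at least
\[
\Big(\frac{n_+-k}{n_-+k}\cdot\frac{m-n_--k}{m-n_++k}\Big)^k\ge e^{-Ck(E+k)/m}.
\]
Now sum Proposition \ref{raise} over all pairs consisting of an element of $\cA$ and one of its lifts.
\end{proof}

\section{Estimates for Double-Sided Bernoulli and Step Boundary Data}
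\label{Estimates}

In this section we prove tail bounds for $S$ that are uniform in the direction, including near the edges of the rarefaction fan. We follow the coupling method of \cite{EJS,EGO}, with Lemma \ref{split} in place of geodesics.

\subsection{Double-Sided Bernoulli Data}

Let $H^{\alpha|\beta}$ be the height function, vanishing at $(0,0)$, for product boundary data of density $\alpha$ on the sites $x\le0$ and $\beta$ on the sites $x>0$. We couple these data monotonically in $\alpha,\beta\in[0,1]$. By \eqref{mono}, $H^{\alpha|\beta}$ is non-increasing in $\alpha$ and non-decreasing in $\beta$. Splitting it at $0$ produces $H^{\alpha|0}$ and $H^{1|\beta}$, and $S=H^{1|0}$.

The next lemma rests on the six-vertex form \cite{LS} of an identity from \cite{Ra,EJS}. Set $\theta(\rho)=\log\frac{\rho}{1-\rho}$.

\begin{lem}\label{EJS}
Let $\alpha,\beta\in(0,1)$ be distinct, and let $x,r\ge0$. Let $\bar\ell$ be the average of $\ell_\rho(x,t)$ over $\rho$ between $\alpha$ and $\beta$, with respect to $d\theta(\rho)$. Then
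\[
\PP\big[H^{\alpha|\beta}(x,t)\ge\bar\ell+r\big]\le e^{-4(\alpha-\beta)r}\ \text{ if $\alpha>\beta$};\qquad
\PP\big[H^{\alpha|\beta}(x,t)\le\bar\ell-r\big]\le e^{-4(\beta-\alpha)r}\ \text{ if $\alpha<\beta$}.
\]
\end{lem}

\begin{proof}
Set $\tau=\theta(\alpha)-\theta(\beta)$, and write $H^{\alpha|\beta}(x,t)=\sum_{i=1}^x\psi(i)-\sum_{y=1}^t\chi_y(x)$. Tilting by $\exp(\tau\sum_{i=1}^x\psi(i))$ changes the density on $[1,x]$ to $\alpha$. Under the tilted law the $\chi_y(x)$ are independent with mean $\varphi(\alpha)$, by Section \ref{Gibbs}. Since $\theta(\varphi(\rho))=\theta(\rho)+\log\kappa$, we obtain
\[
\EE\big[e^{\tau H^{\alpha|\beta}(x,t)}\big]=\Big(\frac{1-\beta}{1-\alpha}\Big)^x\Big(\frac{1-\varphi(\alpha)}{1-\varphi(\beta)}\Big)^t=e^{\tau\bar\ell}.
\]
Now apply Markov's inequality and the bound $\theta'\ge4$.
\end{proof}

\begin{lem}\label{exit}
Let $x\in\Z$, $\delta\in(0,1)$, and $\rho_*=\varrho(x/t)$. Let $\xi$ be the model with boundary data of law $\Upsilon^{(\rho)}$. Each of the following holds with probability at least $1-Ce^{-ct\delta^3}$.
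\begin{enumerate}
\item If $\rho\ge\min\{\rho_*+\delta,1\}$, then $\xi_t\ge\zeta_t$ on $(x,\infty)$. If also $\rho<1$, then $H^{1|\rho}(x,t)\ge g(x,t)$.
\item If $\rho\le\max\{\rho_*-\delta,0\}$, then $\xi_t\le\zeta_t$ on $(-\infty,x]$.
\end{enumerate}
\end{lem}

\begin{proof}
All functions below are evaluated at $(x,t)$. In the first statement we may assume that $\rho<1$, which forces $x>0$. Set $\beta=\rho_*+\delta/3$ and $\alpha=\rho_*+2\delta/3$. As a function of the density, $\ell$ has derivative at least $ct\delta$ on $[\beta,1]$. Moreover, $\theta'$ varies by a factor of at most $4$ on $[\beta,\alpha]$. So the average of $\ell$ over $[\alpha,\rho]$ is at least $\ell_\alpha$, and its average over $[\beta,\alpha]$ is at most $\ell_\alpha-4r$, for some $r=ct\delta^2$. By Lemma \ref{EJS}, with the required probability,
\[
H^{\alpha|\rho}\ge\ell_\alpha-r;\qquad H^{\rho|0}\le H^{\alpha|0}\le H^{\alpha|\beta}\le\ell_\alpha-3r.
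\]
We may also assume that $\sd\le r$ in the splittings of $H^{\alpha|\rho}$ and of $H^{\rho|\rho}$ at $0$. The first part of Lemma \ref{split}, applied to $H^{\alpha|\rho}$, then forces $H^{1|\rho}\ge\ell_\alpha-2r\ge g$. Hence $H^{1|\rho}-H^{\rho|0}\ge r$, and the second part, applied to $H^{\rho|\rho}$, gives $\xi_t\ge\zeta_t$ on $(x,\infty)$.

In the second statement we may assume that $\rho>0$ and $x>0$. With $\beta=\rho_*-\delta/3$ and $\alpha=\rho_*-2\delta/3$, we similarly get $H^{\rho|\alpha}\ge\ell_\alpha-r$ and $H^{1|\rho}\le H^{1|\alpha}\le H^{\beta|\alpha}\le\ell_\alpha-3r$. So $H^{1|\rho}-H^{\rho|0}\le-r$, and we conclude as before.
\end{proof}

\subsection{Step Data}

If $R$ is a centered Bernoulli random walk, then $e^{8\delta(R(j)-\delta j)}$ is a supermartingale, by Hoeffding's lemma. Hence
\begin{equation}\label{walk}
\PP\big[R(j)\ge\delta j+r\text{ for some }j\ge0\big]\le e^{-8\delta r}.
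\end{equation}
Combine this with Lemma \ref{exit} and the fact that $\xi_t$ has law $\Upsilon^{(\rho)}$. We find that, for any $x\in\Z$, $\delta\in(0,1)$, and $r>0$, with probability at least $1-Ce^{-ct\delta^3}-2e^{-8\delta r}$,
\begin{equation}\label{tangent}
S(x',t)-S(x,t)\le\varrho(x/t)(x'-x)+2\delta|x'-x|+r,\qquad\text{for all $x'\in\Z$.}
\end{equation}
Now suppose that $|x'-x|\le m$, where $(\log t)^3\le m\le10t^{2/3}$. Apply \eqref{tangent} at both $x$ and $x'$, with $\delta=m^{-1/2}\log t$ and $r=m^{1/2}\log t$. Since $\varrho$ is Lipschitz and $m^2/t\le Cm^{1/2}$, it is overwhelmingly likely that
\begin{equation}\label{twopoint}
\big|S(x',t)-S(x,t)-\varrho(x/t)(x'-x)\big|\le Cm^{1/2}\log t.
\end{equation}

\begin{prop}\label{tails}
For all $x\in\Z$ and $1\le\varsigma\le\log t$, we have $\PP\big[|S(x,t)-g(x,t)|\ge\varsigma t^{1/3}\big]\le Ce^{-c\varsigma^{3/2}}$.
\end{prop}

\begin{proof}
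We may assume that $t$ is large. Set $\delta=c_2\varsigma^{1/2}t^{-1/3}$, for a small constant $c_2$. It suffices to show that $|S(x,t)-g(x,t)|\le Ct\delta^2+(\log t)^3$ with probability at least $1-Ce^{-ct\delta^3}$, where $c,C$ do not depend on $c_2$. Each event below has at least this probability.

We first reduce to the case when $\rho_*=\varrho(x/t)$ lies in $[4\delta,1-4\delta]$. The functions $S(\cdot,t)$ and $g(\cdot,t)$ are non-positive and non-decreasing. By \eqref{curv}, $g\ge-Ct\delta^2$ at the largest $x$ in the above range, so the estimate there implies it for all larger $x$. The same argument applies to smaller $x$, since $S(x,t)-(x-t)$ and $g(x,t)-(x-t)$ are non-positive and non-increasing.

Set $\rho=\rho_*+\delta$. Lemma \ref{EJS} and \eqref{curv} give the upper bound $S(x,t)\le H^{\rho|\rho_*}(x,t)\le g(x,t)+Ct\delta^2$.

For the lower bound, set $f(z)=H^{1|\rho}(z,0)$, which is independent of the noise. Lemma \ref{exit}, Proposition \ref{var}, and Lemma \ref{reverse} together give
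\begin{equation}\label{maxlower}
\max_{z\ge0}\big(f(z)+S(x-z,t)\big)\ge g(x,t)-(\log t)^3.
\end{equation}
Choose an integer $0\le z_1\le Ct\delta$ with $\varrho((x-z_1)/t)\ge\rho_*+4\delta$. By \eqref{walk}, and by \eqref{tangent} at $x$ and at $x-z_1$,
\begin{align*}
f(z)&\le(\rho_*+2\delta)z+t\delta^2&&\text{for $z\ge0$};\\
S(x-z,t)&\le S(x,t)-(\rho_*-2\delta)z+t\delta^2&&\text{for $0\le z\le z_1$};\\
S(x-z,t)&\le S(x-z_1,t)-(\rho_*+2\delta)(z-z_1)+t\delta^2&&\text{for $z\ge z_1$}.
\end{align*}
So the left side of \eqref{maxlower} is at most $S(x,t)+4\delta z_1+3t\delta^2$, which proves the lower bound.
\end{proof}

Propositions \ref{var} and \ref{tails}, with a union bound over $z$, give the following estimate on $\fH$.

\begin{cor}\label{plane}
For any boundary data, $x\in\Z$, and $1\le\varsigma\le\log t$,
\[
\PP\big[|H(x,t)-\fP_tH_0(x)|\ge2\varsigma t^{1/3}\big]\le Cte^{-c\varsigma^{3/2}}.
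\]
\end{cor}

For Theorem \ref{meso} we need a maximal inequality with no logarithmic loss.

\begin{lem}\label{maximal}
Fix $\rho\in(0,1)$ and $\gamma,C_2>0$, and let $x_0=\varphi'(\rho)t+O(1)$ be an integer. Then
\[
\lim_{A\to\infty}\limsup_{t\to\infty}\PP\Big[\max_{|a|,|a'|\le C_2t}\Big(S_a(x_0+a',t)-g(x_0+a'-a,t)-\gamma\frac{a^2+a'^2}{t}\Big)\ge At^{1/3}\Big]=0.
\]
\end{lem}

\begin{proof}
By Proposition \ref{tails}, it is overwhelmingly likely that all terms with $|a|+|a'|\ge t^{2/3}\log t$ are negative. Cover the remaining pairs by squares of side $t^{2/3}$, indexed by $(i,j)\in\Z^2$. On such a square, $\gamma(a^2+a'^2)/t\ge(c(i^2+j^2)-C)t^{1/3}$. It therefore suffices to show, for each square and each $\varsigma\ge1$, that the maximum of $S-g$ over it exceeds $C\varsigma t^{1/3}$ with probability at most $Ce^{-c\varsigma}$.

After a translation, we must bound $S_a(y,t)-g(y-a,t)$ for $|a|,|y-x|\le t^{2/3}$, where $\rho_*=\varrho(x/t)=\rho+o(1)$. Let $H=H^{\rho_*|\rho_*}$ and $\widetilde H=H-\ell_{\rho_*}$. By \eqref{lower} and \eqref{curv},
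\[
S_a(y,t)-g(y-a,t)\le\widetilde H(x,t)+\big(\widetilde H(y,t)-\widetilde H(x,t)\big)-\widetilde H(a,0)+Ct^{1/3}.
\]
Set $\delta=t^{-1/3}$. The second and third terms on the right are centered random walks, which \eqref{walk} bounds as required. For the first, Lemma \ref{split} gives $H\le\max\{H^{\rho_*|\rho_*-\delta},H^{\rho_*+\delta|\rho_*}\}+\sd$ at $(x,t)$, and we apply Lemma \ref{EJS} and \eqref{curv}.
\end{proof}

\section{Proof of Theorem \ref{global}}
\label{ProofGlobal}

In this section we transfer Corollary \ref{plane} to the cylinder, and then use Corollary \ref{lift} to show that the resulting bound is attained.

\subsection{The Upper Bound}

We claim that, with probability at least $1-CN^{-p}$,
\begin{equation}\label{strip}
\sup_{x\in\R}|H_{s+t}(x)-\fP_tH_s(x)|\le CN^{1/3}(\log N)^{2/3},\qquad\text{for all $s$ and all $t\le\min\{c_0N,L-s\}$.}
\end{equation}
If $t\le N^{1/3}$, this holds because both functions lie between $H_s-t$ and $H_s$. Otherwise, apply Lemma \ref{cylinder} and Corollary \ref{plane}, with $\varsigma$ a large multiple of $(\log N)^{2/3}$. The difference in \eqref{strip} is $N$-periodic and $1$-Lipschitz in $x$, so a union bound over $O(N^3)$ integer triples $(x,s,t)$ proves the claim. Since $(\fP_t)$ is a semigroup of contractions, applying \eqref{strip} a bounded number of times gives the first statement of the theorem.

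\subsection{The Lower Bound}

We may take the arc to be $(-\lfloor N/2\rfloor,0]$. Let $t=\lfloor cN\rfloor$, with $c$ small. For $x\in[0,\kappa t]$ we then have $\fP_tH_0(x)=g(x,t)$. By Lemmas \ref{speed} and \ref{cylinder}, we may also assume that $H(x,t)=S(x,t)$ for these $x$. Set $\varsigma=c_3(\log t)^{2/3}$, and let $\cA$ be the set of values of $\zeta_t$ for which
\begin{equation}\label{tube}
|S(x,t)-g(x,t)|\le\varsigma t^{1/3}
\end{equation}
holds for all integers $x\in[0,\kappa t]$. We must show that $\PP[\zeta_t\in\cA]\to0$ if $c_3$ is small.

Set $m=\lceil\varsigma^{1/2}t^{2/3}\rceil$ and $k=\lceil3\varsigma t^{1/3}\rceil$. There are at least $ct/m$ indices $i$ with $\varrho(im/t)\in[\frac13,\frac23]$. For each of them, \eqref{tube} shows that Corollary \ref{lift} applies with $E=C\varsigma t^{1/3}$. An element of $\cA^{i,k}$ violates \eqref{tube} at $x=im$, and satisfies it for all $x\in[0,(i-1)m]$. So the sets $\cA^{i,k}$ are disjoint, and
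\[
1\ge\sum_i\PP[\zeta_t\in\cA^{i,k}]\ge c\,\varsigma^{-1/2}t^{1/3}e^{-C\varsigma^{3/2}}\,\PP[\zeta_t\in\cA].
\]
If $c_3$ is small, then $e^{C\varsigma^{3/2}}\le t^{1/6}$, which completes the proof. \qed

\section{Proof of Theorem \ref{local}}
\label{ProofLocal}

In this section we first give conditions on deterministic boundary data on $\fH$ under which the model is locally stationary. We then prove Theorem \ref{local}, assuming Proposition \ref{noshock}, which states that the model is likely to satisfy one of these conditions shortly before it reaches the point of interest.

\subsection{Criteria for Local Stationarity}

In the next lemma we allow $z_\pm=\pm\infty$, with the conventions $\zeta^{-\infty}\equiv0$ and $\zeta^{\infty}\equiv1$.

\begin{lem}\label{sandwich}
Let $\rho\in[0,1]$ and $\delta\in(0,1)$, and let $I=(x_-,x_+]$ be an interval of $n$ sites. Suppose that $z_-$ and $z_+$ satisfy $|\varrho((x-z_\pm)/t)-\rho|\le\delta$ for all $x\in[x_-,x_+]$. Then the total variation distance on $I$ between $\eta_t$ and $\Upsilon^{(\rho)}$ is at most
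\[
1-\PP\big[\zeta_t^{z_-}\le\eta_t\le\zeta_t^{z_+}\text{ on }I\big]+Ce^{-ct\delta^3}+C\delta n.
\]
If $\rho\in[\eps,1-\eps]$ for some fixed $\eps>0$, then $C\delta n$ can be replaced by $C\delta n^{1/2}$.
\end{lem}

\begin{proof}
Let $\xi^-\le\xi^+$ be stationary models with densities $\rho_-=\max\{\rho-2\delta,0\}$ and $\rho_+=\min\{\rho+2\delta,1\}$. By Lemma \ref{exit}, translated by $z_\pm$, we have $\xi_t^-\le\zeta_t^{z_-}$ and $\zeta_t^{z_+}\le\xi_t^+$ on $I$, with probability at least $1-Ce^{-ct\delta^3}$. If also $\zeta_t^{z_-}\le\eta_t\le\zeta_t^{z_+}$ and $\xi_t^-=\xi_t^+$ on $I$, then $\eta_t=\xi_t^+$ there.

By a union bound, both the probability that $\xi_t^-$ and $\xi_t^+$ differ on $I$, and the distance on $I$ between $\Upsilon^{(\rho_+)}$ and $\Upsilon^{(\rho)}$, are at most $4\delta n$. For the last statement we may assume that $\delta<\eps/4$. Coupling $\xi_0^\pm$ as in Proposition \ref{queue} then bounds both quantities by $C\delta n^{1/2}$.
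\end{proof}

Let $\mathscr K$ be the set of probability measures on $\{0,1\}^\Z$ under which $\PP[\inv\ge j]\le C_1e^{-c_1j}$ for all $j$, with the constants from Lemma \ref{split}. This set is convex. It is weakly compact, since $\inv$ is lower semicontinuous.

\begin{lem}\label{criterion}
Let $I=(x-n,x+n]$ with $n\ge1$, and suppose that $K\ge10(n+t^{1/3}\log t)$ and $n/t+t^{-1/3}\log t\le\delta\le\frac14$. The following statements hold, with errors $o(1)$ that tend to $0$ uniformly as $t\to\infty$.
\begin{enumerate}
\item If $\cR_K(H_0;x,t)\subseteq[\rho-\delta,\rho+\delta]$ for some $\rho\in[0,1]$, then the total variation distance on $I$ between $\eta_t$ and $\Upsilon^{(\rho)}$ is at most $C\delta n+o(1)$. It is at most $C\delta n^{1/2}+o(1)$ if $\rho\in[\eps,1-\eps]$ for some fixed $\eps>0$.
\item If $\cR_{2K}(H_0;x,t)\subseteq[0,\delta]\cup[1-\delta,1]$ and $\cR_K(H_0;x,t)$ meets both intervals, then the total variation distance on $I$ between $\eta_t$ and some element of $\mathscr K$ is at most $C\delta n+o(1)$.
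\end{enumerate}
\end{lem}

\begin{proof}
Since $g(\cdot,t)$ has slopes in $[0,1]$, the quantities $\fP_tH_0^{\le z}(x)$ and $\fP_tH_0^{\ge z}(x)$ are the suprema of $H_0(y)+g(x-y,t)$ over $y\le z$ and over $y\ge z$, respectively.

For the first statement, let $[z_-,z_+]$ be the smallest interval with endpoints in $\Z\cup\{\pm\infty\}$ containing all $K$-optimal points. If $z_+$ is finite, then $\fP_tH_0^{\ge z_+}(x)\le\fP_tH_0^{\le z_+}(x)-K$. By Corollary \ref{plane}, it is then overwhelmingly likely that
\[
(H^{\ge z_+}-H^{\le z_+})(x+n,t)\le n-K+4t^{1/3}\log t\le-K/2.
\]
So Lemma \ref{split} gives $\eta_t\le\zeta_t^{z_+}$ on $I$, with probability $1-o(1)$. This is trivial if $z_+=\infty$. In the same way, $\eta_t\ge\zeta_t^{z_-}$ on $I$ with probability $1-o(1)$. Now apply Lemma \ref{sandwich}, with $C\delta$ in place of $\delta$; if $C\delta\ge1$, there is nothing to prove.

For the second statement, split at $z=\lfloor x-\varphi'(\frac12)t\rfloor$, which is not $2K$-optimal. By assumption, $\fP_tH_0^{\le z}(x)\ge\fP_tH_0(x)-K$. Since $H_0^{\le z}\le H_0$, any $K$-optimal point for $H_0^{\le z}$ is $2K$-optimal for $H_0$. It must also lie to the left of $z$, since otherwise $z$ would be $K$-optimal for $H_0^{\le z}$. Hence $\cR_K(H_0^{\le z};x,t)\subseteq[0,\delta]$, and similarly $\cR_K(H_0^{\ge z};x,t)\subseteq[1-\delta,1]$.

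By the first statement, with probability at least $1-C\delta n-o(1)$, we have $\eta_t^{\le z}\equiv0$ and $\eta_t^{\ge z}\equiv1$ on $I$. On this event $\eta_t|_I$ has at most $\sd$ inversions, by Lemma \ref{split}. Extend it by zeros on the left and ones on the right; off this event, take the empty configuration instead. The resulting configuration has its law in $\mathscr K$.
\end{proof}

\begin{lem}\label{blocking}
If $\eta_0\in\Omega_j$, then the total variation distance between the law of $\eta_t$ and $\nu_{j+t}$ tends to $0$ as $t\to\infty$. If instead the law of $\eta_0$ lies in $\mathscr K$, then the distance from the law of $\eta_t$ to the set of mixtures of $\Upsilon^{(0)}$, $\Upsilon^{(1)}$, and the $\nu_j$ tends to $0$, uniformly over $\mathscr K$.
\end{lem}

\begin{proof}
The process $\eta_t(\cdot+t)$ is a Markov chain on $\Omega_j$, and its invariant probability measure $\nu_j$ charges every state. With positive probability, a row has $X=0$ and $Y=1$ on any given finite interval. If this interval is large enough, then the row performs one pass of a bubble sort, which fixes $\mathbf 1_{x>j}$ and decreases $\inv$ for any other state. So the chain is irreducible, aperiodic, and positive recurrent, which gives the first statement. The second follows, because a nonconstant configuration with at most $m$ inversions lies in some $\Omega_j$, and up to translation there are finitely many of these.
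\end{proof}

\subsection{Reduction to the Absence of a Nearby Shock}

For a large integer $s$ and a large constant $C_3$, set
\begin{equation}\label{scales}
t=\big\lfloor s^{2/3}(\log s)^{-6}\big\rfloor;\qquad K=s^{1/3}(\log s)^{-2};\qquad\delta=C_3s^{-1/6}(\log s)^2.
\end{equation}
The following proposition will be proved in Section \ref{ProofNoShock}.

\begin{prop}\label{noshock}
Fix $\eps\in(0,\frac18)$. For any boundary data on $\fH$ and any $x\in\Z$, the random set $\cR'=\cR_{2K}(H_s;x,t)$ has the following two properties, with probability at least $1-C/\log s$.
\begin{enumerate}
\item Either $\cR'$ has diameter at most $\delta$, or $\cR'\subseteq[0,2\eps]\cup[1-2\eps,1]$.
\item Every element of $\cR'$ is within $\delta$ of $\cR_{s^{2/3}}(H_0;x,s)$.
\end{enumerate}
\end{prop}

\begin{proof}[Proof of Theorem \ref{local} Assuming Proposition \ref{noshock}]
Set $\sigma=\frac12\min\{c_0,v\}$ and $s=\lfloor\sigma N\rfloor$, and adopt \eqref{scales}. We first check that
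\begin{equation}\label{inclusion}
\cR_0\big(h(\cdot,v-\sigma);u,\sigma\big)\subseteq\cR.
\end{equation}
Given $\rho$ in the left side, set $z=u-\varphi'(\rho)\sigma$, pick $\rho'\in\cR(z,v-\sigma)$, and set $z'=z-\varphi'(\rho')(v-\sigma)$. Then
\[
h(u,v)=h_0(z')+g(z-z',v-\sigma)+g(u-z,\sigma)\le h_0(z')+g(u-z',v)\le h(u,v).
\]
So equality holds throughout. The three values of $g$ must then have the same minimizing density, which gives $\rho=\rho'\in\cR$.

Let $V'_N$ be any integers with $V'_N/N\to v$. Condition on row $V'_N-s-t$, and use Lemma \ref{cylinder} to replace the model above it by the half-plane model. By Theorem \ref{global} and \eqref{data}, the rescaled height function on this row converges to $h(\cdot,v-\sigma)$, locally uniformly in probability. Apply Proposition \ref{noshock} with $x=U_N$. Its second part, \eqref{inclusion}, and compactness show that, with probability $1-o(1)$, the set $\cR'$ lies in an $o(1)$-neighborhood of $\cR$.

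Now condition also on row $V'_N-t$, which determines $\cR'$. We will apply Lemma \ref{criterion} to the remaining $t$ rows. Its assumptions on $K$ and $\delta$ hold for large $N$, as long as $n=O(N^{1/3}(\log N)^{-5})$.

To prove the second part of the theorem, choose $\eps$ so that $\cR\subset(3\eps,1-3\eps)$. Then $\cR'$ has diameter at most $\delta$ with probability $1-o(1)$. Let $\pi_N$ be the law of $\min\cR'$, and take $V'_N=V_N-k_N-1$ and $n=5C_0k_N$. Since $\delta n^{1/2}=O((\log N)^{-1/2})$, the claim follows from Lemma \ref{criterion} and Remark \ref{rowbox}.

To prove the first part, let $\mathscr M$ be the set of mixtures of the $\Upsilon^{(\rho)}$ with $\rho\in\cR$ and, if $\{0,1\}\subseteq\cR$, of elements of $\mathscr K$. This set is convex and compact. Fix $n$, and take $\eps$ so small that $\cR$ meets $[0,3\eps]$ only if $0\in\cR$, and meets $[1-3\eps,1]$ only if $1\in\cR$. Let $\cR''\subseteq\cR'$ be defined as $\cR'$ is, with $K$ in place of $2K$. With probability $1-o(1)$, one of the following cases occurs.
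\begin{itemize}
\item The set $\cR'$ has diameter at most $\delta$. Then the first part of Lemma \ref{criterion} applies, with a density within $o(1)$ of $\cR$.
\item The set $\cR''$ lies in $[0,2\eps]$ or in $[1-2\eps,1]$. Then the first part applies with $2\eps$ in place of $\delta$, and with a density in $\{0,1\}\cap\cR$.
\item The set $\cR'$ lies in the union of these two intervals, and $\cR''$ meets both. Then $\{0,1\}\subseteq\cR$, and the second part applies with $2\eps$ in place of $\delta$.
\end{itemize}
Averaging over the conditioning, the law of $\eta_{V'_N}(U_N+\cdot)$ on $(-n,n]$ is within $C\eps n+o(1)$ of an element of $\mathscr M$, where $C$ does not depend on $\eps$. Letting $N\to\infty$, $\eps\to0$, and $n\to\infty$ in this order, we find that all limit points of the law of this row lie in $\mathscr M$.

Finally, let $\mathcal P$ be a limit point of $\mathcal P_N$, and let $T\ge1$. Taking $V'_N=V_N-2T$ shows that the law of row $-2T$ under $\mathcal P$ lies in $\mathscr M$. By Lemmas \ref{speed} and \ref{cylinder}, the rows above it follow the half-plane model. So, by Lemma \ref{blocking}, the restriction of $\mathcal P$ to the rows above $-T$ is close in total variation to a mixture of the stated form, with an error that tends to $0$ as $T\to\infty$. The set of such mixtures is weakly closed, since the family of measures being mixed is compact. It therefore contains $\mathcal P$.
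\end{proof}

\section{Proof of Proposition \ref{noshock}}
\label{ProofNoShock}

In this section we show that near ties between distant points in the variational formula are unlikely, and deduce Proposition \ref{noshock}.

\subsection{Near Ties}

\begin{prop}\label{ties}
Fix $\eps>0$. Let $t\ge2$, $K\ge1$, and $m=\lceil t^{2/3}\rceil$. Let $f$ be any real function on $[0,2C_0t]\cap\Z$, and set $F=f+S(\cdot,t)$. The probability that there exist $y,y'$ with
\begin{equation}\label{tie}
\min\{F(y),F(y')\}\ge\max F-K;\qquad\varrho(y/t)\in[\eps,1-\eps];\qquad|y-y'|>5m
\end{equation}
is at most $CKt^{-1/3}\log t$, where $C$ does not depend on $f$.
\end{prop}

\begin{proof}
Set $k_*=t^{1/3}/\log t$. We may assume that $t$ is large and that $4K\le k_*$. By \eqref{twopoint}, it is overwhelmingly likely that, for every $y\in[0,2C_0t]$, each interval of $m$ sites in $[y-3m,y+3m]$ contains $\varrho(y/t)m$ particles of $\zeta_t$, up to an error $E=Ct^{1/3}\log t$. Let $\cA_i$ be the set of values of $\zeta_t$ that have this property and satisfy \eqref{tie} for some $y\in[im,(i+1)m)$ and some $y'$. For $K<k\le k_*$ we have $k(E+k)\le Cm$, so Corollary \ref{lift} gives
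\begin{equation}\label{liftbound}
\PP[\zeta_t\in\cA_i^{i,k}]\ge c\,\PP[\zeta_t\in\cA_i].
\end{equation}

We claim that any configuration lies in $\cA_i^{i,k}$ for at most $3(2K+1)$ such pairs $(i,k)$. Consider an element of $\cA_i$ with associated $F,y,y'$, and let $\widetilde F$ be the function associated with one of its $(i,k)$-lifts. Then $\widetilde F=F$ outside $J=((i-1)m,(i+2)m)$, and
\[
\max F+k-K\le\widetilde F(y)\le\max\widetilde F\le\max F+k.
\]
Since $k>K$, the leftmost maximizer $y_*$ of $\widetilde F$ lies in $J$. So $\widetilde F$ determines $i$ up to three choices. Next, the set of points at distance more than $3m$ from $y_*$ is disjoint from $J$. It contains $y'$, because $|y-y_*|\le2m$. So the maximum of $\widetilde F$ over this set lies in $[\max F-K,\max F]$, and
\[
k-K\le\max\widetilde F-\max_{|z-y_*|>3m}\widetilde F(z)\le k+K.
\]
Thus $\widetilde F$ determines $k$ up to $2K+1$ choices, which proves the claim.

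Summing \eqref{liftbound} over $i$ and $k$ now gives $ck_*\sum_i\PP[\zeta_t\in\cA_i]\le3(2K+1)$, and the proposition follows.
\end{proof}

\subsection{Localizing the Characteristics}

\begin{proof}[Proof of Proposition \ref{noshock}]
We may assume that $s$ is large. For integers $y\in[x-2C_0s,x]$, set
\[
\rho_y=\varrho\big((x-y)/s\big);\qquad F(y)=H_0(y)-\varphi(\rho_y)t+S_y(x,s).
\]
By \eqref{scales}, $t^{1/2}\log s\le K$. So Proposition \ref{var}, \eqref{lower}, and \eqref{twopoint} make it overwhelmingly likely that, for all $z\in[x-\kappa t,x]$,
\[
H_s(z)=\max_y\big(H_0(y)+S_y(x,s)+\rho_y(z-x)\big)+O(K).
\]
Taking $z=x-\varphi'(\rho)t$, we obtain for all $\rho\in[0,1]$ that
\begin{equation}\label{expansion}
H_s\big(x-\varphi'(\rho)t\big)+g\big(\varphi'(\rho)t,t\big)=\max_y\big(F(y)-\Lambda(\rho_y,\rho)\big)+O(K),
\end{equation}
where $\Lambda(\rho',\rho)=(\ell_{\rho'}-g)(\varphi'(\rho)t,t)$. By \eqref{curv}, $\Lambda(\rho,\rho)=0$ and $\Lambda(\rho',\rho)\ge ct(\rho'-\rho)^2$. In particular, the maximum of \eqref{expansion} over $\rho$ is $\max F+O(K)$. So there is a constant $C_4$ such that, for every $\rho\in\cR'$, some $y$ satisfies
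\begin{equation}\label{near}
F(y)\ge\max F-C_4K;\qquad|\rho-\rho_y|\le C_4(K/t)^{1/2}\le\delta/3.
\end{equation}
The last inequality holds if $C_3$ is large enough.

Let $\mathcal Y$ be the set of all $y$ satisfying the first inequality in \eqref{near}. Apply Lemma \ref{reverse} and Proposition \ref{ties} at time $s$. With probability at least $1-CKs^{-1/3}\log s=1-C/\log s$, either $\mathcal Y$ has diameter at most $10\lceil s^{2/3}\rceil$, or $\rho_y\notin[\eps,1-\eps]$ for all $y\in\mathcal Y$. In the former case, the $\rho_y$ with $y\in\mathcal Y$ differ by $O(s^{-1/3})$. By \eqref{near}, this gives the first property.

By Proposition \ref{tails}, it is overwhelmingly likely that $|F(y)-H_0(y)-g(x-y,s)|\le t+s^{1/3}\log s$ for all $y$. Then every $y\in\mathcal Y$ is $s^{2/3}$-optimal for $\fP_sH_0(x)$, which gives the second property.
\end{proof}

\section{Proof of Theorem \ref{meso}}
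\label{ProofMeso}

In this section we prove Theorem \ref{meso}. The characteristic through a regular point extends for some further time. We propagate this property along the cylinder with errors of order $N^{1/3}$, and then apply Lemma \ref{sandwich}. Constants may now depend on $\Psi$, on $(u,v)$, and on the implicit constant in the bound on $e_N$. We write $\OP$ for random variables that are tight after division by $N^{1/3}$. We may assume that $k=k_N$ tends to infinity.

\subsection{Propagation Along the Characteristic}

Set $\vartheta=\varphi'(\rho)$ and $x_s=\lfloor N(u-\vartheta v)+\vartheta s\rfloor$, and define
\begin{gather*}
J_T(a)=(\ell_\rho-g)(\vartheta T-a,T);\qquad\bar H_s(a)=H_s(x_s+a)-H_s(x_s)-\rho a;\\
\Theta(s,T)=\sup_{a\in\R}\big(\bar H_s(a)-J_T(a)\big)=\fP_TH_s(x_s+\vartheta T)-H_s(x_s)-g(\vartheta T,T).
\end{gather*}
The supremum is nonnegative, and is attained at some $|a|\le\kappa T$.

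Regularity gives $\cR(u,v)=\{\rho\}$ and $h(u+a,v)\le h(u,v)+\rho a+Aa^2$. By \eqref{curv}, $J_\sigma(a)\ge ca^2/\sigma$ whenever $\vartheta-a/\sigma\in[\kappa^{-1},\kappa]$. So, for a small fixed $\sigma>0$, the supremum defining $\fP_\sigma h(\cdot,v)$ at $u+\vartheta\sigma$ is attained at $u$. Therefore
\[
h(u+\vartheta\sigma,v+\sigma)=h(u,v)+g(\vartheta\sigma,\sigma)=h_0(u-\vartheta v)+g\big(\vartheta(v+\sigma),v+\sigma\big).
\]
Since $e_N=O(N^{-2/3})$, it follows that
\begin{equation}\label{start}
\Theta\big(0,(v+\sigma)N\big)=O(N^{1/3}).
\end{equation}

Divide $[0,V_N-k-1]$ into a fixed number $M$ of intervals, with integer lengths between $cN$ and $c_0N$. Set $\tau=\sigma N/(2M+2)$. We will use two properties of $J$. First, the superadditivity of $g$ gives
\begin{equation}\label{sub}
J_{T+T'}(a+a')\le J_T(a)+J_{T'}(a').
\end{equation}
Second, for any fixed $C_5$ there is a constant $\gamma>0$ such that
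\begin{equation}\label{gain}
J_{T+\tau}(a)+\gamma a^2/N\le J_T(a),\qquad\text{if $\tau\le T\le C_5N$ and $|a|\le C_5N$.}
\end{equation}
Indeed, $J_T(a)=TJ_1(a/T)$, where $J_1$ is convex, $J_1(0)=0$, and $J_1''\ge c$ near $0$. Hence $\partial_TJ_T(a)=-\int_0^{a/T}yJ_1''(y)\,dy\le-c\min\{a^2/T^2,1\}$, which implies \eqref{gain}. We fix $C_5$ large enough to cover all values of $T$, $a$, and $a'$ used below.

\begin{lem}\label{propagate}
Let $[s,s+r]$ be one of the above intervals, and suppose that $r+3\tau\le T\le(v+\sigma)N$. If $\Theta(s,T)=\OP$, then $\Theta(s+r,T-r-2\tau)=\OP$.
\end{lem}

\begin{proof}
We claim that, uniformly over $|a'|\le\kappa T$,
\[
H_{s+r}(x_{s+r}+a')\le\max_{|a|\le C_5N}\Big(H_s(x_s+a)+g(\vartheta r+a'-a,r)+\gamma\frac{a^2+a'^2}{N}\Big)+\OP.
\]
For $|a'|\le N/8$, this follows from Lemma \ref{cylinder}, Proposition \ref{var}, and Lemma \ref{maximal}. For larger $|a'|$ it follows from \eqref{strip}, since then $\gamma a'^2/N\ge cN$. In the other direction, Lemma \ref{cylinder}, \eqref{lower}, and Proposition \ref{tails} give
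\[
H_{s+r}(x_{s+r})\ge H_s(x_s)+g(\vartheta r,r)-\OP.
\]
Subtracting these estimates, and using $\bar H_s\le J_T+\Theta(s,T)$, we obtain
\[
\bar H_{s+r}(a')\le\max_{|a|\le C_5N}\Big(J_T(a)-J_r(a-a')+\gamma\frac{a^2+a'^2}{N}\Big)+\OP.
\]
By \eqref{gain} and \eqref{sub},
\begin{equation}\label{combine}
J_T(a)+\gamma a^2/N\le J_{T-\tau}(a)\le J_r(a-a')+J_{T-r-\tau}(a').
\end{equation}
A second application of \eqref{gain} now gives $\bar H_{s+r}(a')\le J_{T-r-2\tau}(a')+\OP$, as required.
\end{proof}

\subsection{Comparison With Stationary Data}

\begin{proof}[Proof of Theorem \ref{meso}]
Let $[s,s+r]$ be the last interval, so $s+r=V_N-k-1$. By \eqref{start} and $M-1$ applications of Lemma \ref{propagate}, we have $\Theta(s,T)=\OP$ for some $T\in[r+4\tau,(v+\sigma)N]$. Condition on row $s$, and use Lemma \ref{cylinder} to replace the model above it by the half-plane model, in which we measure time from row $s$.

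Since $x_{s+r}=U_N+O(k)$, we can choose $n=O(k)$ so that, with $x_\pm=x_{s+r}\pm n$, the interval $I=(x_-,x_+]$ contains the one in Remark \ref{rowbox}. Note that $n^2/N=o(N^{1/3})$. Let $B\ge1$, and set
\[
z_\pm=x_s\pm\lceil BN^{2/3}\rceil;\qquad Z=H_s(x_s)+\ell_\rho(x_+-x_s,r).
\]
By \eqref{lower}, Proposition \ref{tails}, and \eqref{curv},
\[
H^{\le z_+}(x_+,r)\ge H_s(x_s)+S_{x_s}(x_+,r)\ge Z-\OP.
\]
On the other hand, Proposition \ref{var} and Lemma \ref{maximal} give, with probability $1-o(1)$,
\begin{align*}
H^{\ge z_+}(x_+,r)&\le Z+\max_{BN^{2/3}\le a\le C_5N}\Big(J_T(a)-J_r(a-n)+\frac{\gamma a^2}{2N}\Big)+\OP\\
&\le Z-\frac{\gamma}{2}B^2N^{1/3}+\OP.
\end{align*}
In the second line we used \eqref{combine} and the bound $J_{T-r-\tau}(n)=O(n^2/N)$. The terms $\OP$ in these estimates do not depend on $B$. So, by Lemma \ref{split}, the probability that $\eta_r\le\zeta_r^{z_+}$ on $I$ tends to $1$, as first $N$ and then $B$ tend to infinity. The same argument, with $(x_-,z_-)$ in place of $(x_+,z_+)$ and the roles of the two halves exchanged, applies to the event that $\eta_r\ge\zeta_r^{z_-}$ on $I$.

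Now apply Lemma \ref{sandwich} with $\delta=CBN^{-1/3}$. Its remaining error terms are at most $Ce^{-cB^3}+CBN^{-1/3}n^{1/2}$, and the second of these tends to $0$ because $n=o(N^{2/3})$. Letting $N\to\infty$ and then $B\to\infty$, we find that the total variation distance on $I$ between row $V_N-k-1$ and $\Upsilon^{(\rho)}$ tends to $0$. The theorem follows from Remark \ref{rowbox}.
\end{proof}

\end{document}
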